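\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fy}{\mathfrak y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\bA}{\mathbb A}
\newcommand{\tX}{\widetilde X}

\begin{document}

\title[F-rational versus rational singularities]{F-rational rings need not have rational singularities}
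\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A local ring of prime characteristic is called F-rational if its parameter ideals are tightly closed. Such rings are regarded as the counterpart of rational singularities. We construct, in every characteristic $p>0$, an F-rational variety $X$ with a resolution $\pi\colon\tX\to X$ such that $R^i\pi_*\cO_{\tX}\neq0$ for some $i>0$. We also construct non-rational singularities that are Gorenstein and canonical, for every $p$, and others that are both F-rational and klt, for every odd $p$. All of them are deformations of rational singularities.
\end{abstract}

\maketitle

\section{Introduction}

A normal variety $X$ has {\it rational singularities} if it has a resolution $\pi\colon Y\to X$ with $R^i\pi_*\cO_Y=0$ for all $i>0$. This is the condition under which the cohomology of vector bundles on $X$ can be computed on $Y$. In characteristic zero it can be recognized in several ways, which we collect in one statement (see \cite[Section 5.1]{KM} and \cite{El1,El2,Ha,Ko1,MS,Sm}).

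\begin{theorem}\label{thm: classical}
Let $X$ be a normal affine variety over a field of characteristic zero, and let $\pi\colon Y\to X$ be a resolution. The following are equivalent:
\begin{enumerate}[(1)]
\item $X$ has rational singularities.
\item $X$ is Cohen-Macaulay and $\pi_*\omega_Y=\omega_X$.
\item The map $\cO_X\to\mathbf R\pi_*\cO_Y$ splits in the derived category.
\item The reduction of $X$ modulo $p$ is F-rational for all $p\gg0$.
\end{enumerate}
These conditions hold if $X$ is klt, and they are preserved by small deformations.
\end{theorem}

Now let $(R,\m)$ be an excellent local domain of dimension $d$ and of fixed characteristic $p>0$. It is {\it F-rational} if $\fq^*=\fq$ for every parameter ideal $\fq$, where $\fq^*$ is the tight closure \cite{FW}. Goto--Nakamura \cite{GN} characterized this property by the equality $e(\fq,R)=\ell(R/\fq^*)$. Ma--Quy \cite{MQ} studied the difference of the two sides by means of the complex $\tau^{<d,*}\mathbf R\Gamma_\m R$, which is zero exactly when $R$ is F-rational. It is natural to ask whether this algebraic obstruction controls the geometric one, that is, whether an F-rational ring that has a resolution has rational singularities. Smith \cite{Sm} proved that F-rational rings are pseudo-rational, so they satisfy condition (2) above. What is missing is the Grauert--Riemenschneider vanishing $R^i\pi_*\omega_Y=0$ for $i>0$.

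The same question arises for klt singularities. In characteristic $p$ they need not be Cohen-Macaulay \cite{CT,To,Ya}, so one asks whether the Cohen-Macaulay ones are rational. Smooth varieties have rational singularities by a theorem of Chatzistamatiou--R\"ulling \cite{CR}, and so do klt threefolds when $p>5$ \cite{HW,ABL}. Baudin--Kawakami--R\"osler \cite{BKR} proved that $R^1\pi_*\omega_Y=0$ when $X$ is Cohen-Macaulay and of klt type, which settles the klt question in dimension three. Positive answers to both questions were announced in the preprint \cite{Ko2}. They rested on a vanishing statement for birational morphisms of Cohen-Macaulay schemes that is now known to fail, see \cite{IY}. The examples in \cite{IY} have a regular target, and to our knowledge both questions have remained open. We answer them in the negative.

\begin{mainthm}[=Theorem \ref{thm: main}]
Let $k$ be an algebraically closed field of characteristic $p>0$. For each of the following conditions there is a normal Cohen-Macaulay affine variety $X$ over $k$, with a resolution $\pi\colon\tX\to X$, that satisfies the condition and does not have rational singularities.
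\begin{enumerate}[(1)]
\item $X$ is F-rational and $R^1\pi_*\omega_{\tX}\ne0$.
\item $X$ is Gorenstein and canonical.
\item $X$ is F-rational and klt (here we assume $p>2$).
\end{enumerate}
In each case there is a flat family over $\bA^1$ whose fiber over $0$ has rational singularities and whose other closed fibers are isomorphic to $X$.
\end{mainthm}

All the examples are generic hypersurfaces $\sum w_jf_j=0$, where the $f_j$ generate a homogeneous ideal $\fa_++\fa_-$ of a graded ring. The summand $\fa_+$ alone makes the hypersurface F-rational or klt. The summand $\fa_-$ is generated in lower degree and carries a failure of a Kodaira-type vanishing theorem. It changes the multiplier module only in degrees where the canonical module has no elements. Thus $\pi_*\omega_{\tX}$ is unchanged, while a higher direct image becomes nonzero.

Section 2 contains the background we need, and Section 3 computes the cohomology of a resolution of a generic hypersurface. Section 4 constructs the ideals for (1) in a toric ring. Section 5 constructs the ideals for (2) and (3) from the constants of a nilpotent derivation. The Main Theorem is assembled in Section 6.

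\subsection*{Notations and Conventions}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and rings are of finite type over $k$. Varieties are integral. A {\it resolution} is a projective birational morphism from a smooth variety. We follow \cite{KM} for canonical and klt singularities. In particular, a klt variety has $\mathbb Q$-Cartier canonical divisor, and the condition on discrepancies is imposed on all divisorial valuations.

\section{Preliminaries}

\subsection*{Resolutions and duality}
Rationality can be tested on any one resolution, by the following theorem.

\begin{theorem}[{\cite[Theorem 1]{CR}}]\label{thm: CR}
Let $X$ be a variety. Up to isomorphism, the sheaves $R^i\pi_*\cO_Y$ and $R^i\pi_*\omega_Y$ do not depend on the resolution $\pi\colon Y\to X$.
\end{theorem}

If $X$ is normal and Cohen-Macaulay, then the Grothendieck dual of $\cO_X\to\mathbf R\pi_*\cO_Y$ is the trace $\mathbf R\pi_*\omega_Y\to\omega_X$. Hence $X$ has rational singularities if and only if
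\begin{equation}\label{eqn: duality}
\pi_*\omega_Y=\omega_X\quad\text{and}\quad R^i\pi_*\omega_Y=0\ \text{ for all } i>0.
\end{equation}
The first equality holds when $X$ is klt, since all discrepancies are greater than $-1$.

\subsection*{F-rationality and the trace of Frobenius}
Let $R$ be a Cohen-Macaulay domain and let $\Phi_R\colon F_*\omega_R\to\omega_R$ be the trace of Frobenius. We call a submodule of $\omega_R$ {\it stable} if $\Phi_R$ maps it into itself.

\begin{theorem}[{\cite{Sm}, see also \cite[Section 8]{ST}}]\label{thm: Smith}
$R$ is F-rational if and only if $\omega_R$ is its only nonzero stable submodule. In this case $\pi_*\omega_Y=\omega_R$ for every resolution $\pi\colon Y\to\Spec R$.
\end{theorem}

If $R=A/(G)$ with $A$ a Cohen-Macaulay domain and $G\ne0$, then $\omega_R=\omega_A/G\omega_A$, and $\Phi_R^a$ is induced by $\eta\mapsto\Phi_A^a(G^{p^a-1}\eta)$.

\subsection*{Locally toric ideals}
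Let $A=k[\sigma\cap M]$ be a normal toric ring, where $\sigma$ is a cone spanning $M\otimes\mathbb R$. Then $A$ is Cohen-Macaulay and F-rational, and it has rational singularities. Using the invariant volume form of the torus, we identify $\omega_A$ with the span of the monomials $\chi^m$ with $m$ in the interior of $\sigma$. The map $\Phi_A^a$ sends $\chi^m$ to $\chi^{m/p^a}$ if $m\in p^aM$, and to zero otherwise.

We call a nonzero ideal sheaf $\fa$ on a variety $B$ {\it locally toric} if $(B,\fa)$ is \'etale locally isomorphic to an affine toric variety with a monomial ideal.

\begin{theorem}[\cite{Wl1,Wl2}]\label{thm: Wl}
In any characteristic, a variety that is \'etale locally isomorphic to a toric variety has a resolution.
\end{theorem}

The description of $\cJ(\fa)$ in the next lemma is due to Howald \cite{Ho} and Blickle \cite{Bl}.

\begin{lemma}\label{lem: toric}
Let $\fa$ be a locally toric ideal sheaf on $B$. There is a resolution $\rho\colon Y\to B$ such that $\fa\cO_Y=\cO_Y(-D)$ is invertible. For $i>0$ we have $R^i\rho_*\omega_Y=R^i\rho_*\omega_Y(-D)=0$. Moreover $\rho_*\omega_Y=\omega_B$, and on a toric chart
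$$\cJ(\fa):=\rho_*\omega_Y(-D)\subseteq\omega_B$$
is generated by the $\chi^m$ with $m$ in the interior of the Newton polyhedron of $\fa$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm: Wl} to the normalized blowup $B'$ of $\fa$ to obtain $Y$. The other assertions are \'etale local. By Theorem \ref{thm: CR} for $B'$ and the projection formula, we may therefore assume that $B$ is affine toric and $Y$ is a toric resolution. The assertions about $\omega_Y$ now follow from (\ref{eqn: duality}).

The form $\chi^m$ has order $\langle m,v\rangle-1$ along the divisor of $Y$ with primitive vector $v$. So it is a section of $\omega_Y(-D)$ if and only if $\langle m,v\rangle>v(\fa)$ for all these $v$. They include all facet normals of the Newton polyhedron, which gives the description of $\cJ(\fa)$.

Finally, $\Spec_Y\bigoplus_{j\ge0}\cO_Y(-jD)$ is a resolution of an affine toric variety, namely the spectrum of the normalized Rees algebra of $\fa$. Its canonical sheaf pushes forward to $\bigoplus_{j\ge1}\omega_Y(-jD)$, which therefore has no higher cohomology.
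\end{proof}

\section{Generic hypersurfaces}

In this section we convert a statement about an ideal into a statement about a variety. Let $A$ be a normal Cohen-Macaulay domain, and let $\fa=(f_1,\dots,f_r)$ be an ideal of height at least three. The {\it generic hypersurface} of $\fa$, with respect to these generators, is
$$X=\Spec A[w_1,\dots,w_r]/(G),\qquad G=w_1f_1+\dots+w_rf_r.$$
This is a familiar way to pass from ideals to hypersurfaces, see for example \cite{Mu}.

The scheme $X$ is Cohen-Macaulay. Over $\Spec A\setminus V(\fa)$ it is a vector bundle, and the rest of $X$ has codimension at least two. Hence $X$ is a normal variety. It is Gorenstein if $A$ is.

\begin{proposition}\label{prop: generic}
Let $Y\to\Spec A$ be a resolution such that $\fa\cO_Y=\cO_Y(-D)$ is invertible and $H^i(Y,\omega_Y)=0$ for $i>0$. Then $X$ has a resolution $\pi\colon\tX\to X$ with
$$H^i(\tX,\omega_{\tX})\cong H^i(Y,\omega_Y(-D))\otimes_kk[w_1,\dots,w_r]\quad\text{for all }i>0.$$
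If the pair $(\Spec A,\fa)$ is klt, then $X$ is klt.
\end{proposition}

\begin{proof}
Regard $G$ as a section of the pullback of $\cO_Y(-D)$ to $Y\times\bA^r$, and let $\tX$ be its zero scheme. The $f_j$ generate $\cO_Y(-D)$, so $\mathrm{pr}\colon\tX\to Y$ is a vector bundle of rank $r-1$. Thus $\tX$ is smooth, and it is projective and birational over $X$. By adjunction $\omega_{\tX}=\mathrm{pr}^*\omega_Y(-D)$, and we have an exact sequence
$$0\to\omega_Y\otimes_kk[w]\xrightarrow{\ G\ }\omega_Y(-D)\otimes_kk[w]\to\mathrm{pr}_*\omega_{\tX}\to0.$$
Taking cohomology gives the isomorphism.

Put $V=\Spec A$. If $K_V$ is $\mathbb Q$-Cartier, then so is $K_X$, which is its pullback, and $K_{\tX/X}=\mathrm{pr}^*(K_{Y/V}-D)$. If $(V,\fa)$ is klt, then $(Y,D-K_{Y/V})$ has positive log discrepancies. This property is preserved by pullback to a vector bundle, so $X$ is klt.
\end{proof}

\section{An ideal in a toric ring}

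The goal of this section is to construct the F-rational example. Fix a power $q\ge5$ of $p$ and put $n=2q+1$. Let
$$A\subseteq k[u_1,\dots,u_n,y_1,\dots,y_n]$$
be spanned by the monomials whose degree in the $u_i$ is divisible by $q$. This is a normal toric ring, and we grade it by total degree. Put $\Pi=u_1\cdots u_ny_1\cdots y_n$. The canonical module $\omega_A$ is spanned by the monomials of $A$ that are divisible by $\Pi$. It is generated by the monomials $u^\beta\Pi$ with $|\beta|=q-1$. In particular
\begin{equation}\label{eqn: no sections}
[\omega_A]_{2n}=0.
\end{equation}

Let $\fy=(y_1,\dots,y_n)$ and $\fb=(u_1^q-y_1^q,\dots,u_n^q-y_n^q)$, and let $\fc$ be the ideal generated by $A_q$. We set
$$\fa_+=\fy^{q+5}\fc^3,\qquad\fa_-=\fy\fb^4,\qquad\fa=\fa_++\fa_-.$$
The ideal $\fa_+$ is generated by monomials of degree $2n+3$, and $\fa_-$ is generated in degree $2n-1$. Both $\fa_+$ and $\fa$ have radical $\fy$, which has height $n$.

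\begin{proposition}\label{prop: toric nonvanishing}
There is a resolution $Y\to\Spec A$ such that $\fa\cO_Y=\cO_Y(-D)$ is invertible and $H^1(Y,\omega_Y(-D))\ne0$.
\end{proposition}

\begin{proof}
Let $P=\Proj A$ and $B=\Spec_P\bigoplus_{j\ge0}\cO_P(j)$. Then $B$ is a toric variety, projective and birational over $\Spec A$. It is covered by the spectra of the rings $A[z^{-q}]_{\ge0}$, where $z$ runs over the $2n$ variables. On such a chart $\fc\cO_B$ is generated by $z^q$.

Let $\Gamma\subseteq P$ be the zero set of $\fb$, with its reduced structure. Over $P\setminus\Gamma$ we have $\fb\cO_B=\fc\cO_B$, so there $\fa\cO_B$ agrees with a monomial ideal.

The set $\Gamma$ is covered by the open sets $P_i=\{u_iy_i\ne0\}$. By symmetry it suffices to describe $P_1$. It is an open subset of an affine space with coordinates
$$v_1=\Big(\frac{u_1}{y_1}\Big)^q-1,\qquad v_i=\frac{u_i}{u_1}-\frac{y_i}{y_1},\qquad\frac{y_i}{y_1}\qquad(2\le i\le n).$$
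The part of $B$ over $P_1$ is $P_1\times\bA^1$, with fiber coordinate $t=y_1$. Since $q$ is a power of $p$,
$$u_1^q-y_1^q=t^qv_1,\qquad u_i^q-y_i^q=t^q\big(v_i^q+(u_i/u_1)^qv_1\big)\quad(i\ge2).$$
Thus $\Gamma$ is defined by $v_1=\dots=v_n=0$, and
$$\fa\cO_B=t^{2n-1}\big((v_1,v_2^q,\dots,v_n^q)^4+(t^4)\big).$$
This shows that $\fa\cO_B$ is locally toric. Let $Y\to B$ be given by Lemma \ref{lem: toric}.

Push $\cJ(\fa\cO_B)\subseteq\omega_B$ forward to $P$, and let $\cJ\subseteq\cL$ be the parts of degree $2n$. On $P_i$ the sheaf $\cL$ is free with generator $\theta_i=(y_i/u_i)^n\Pi$. Indeed, $\theta_1=t^{2n}\prod_{i\ge2}(u_i/u_1)(y_i/y_1)$ is $t^{2n-1}$ times a local generator of $\omega_B$. By Lemma \ref{lem: toric}, the form $v^\alpha\theta_1$ lies in $\cJ$ if and only if
$$1+(\alpha_1+1)+\sum_{i=2}^n\frac{\alpha_i+1}q>4.$$
Since $n-1=2q$, this holds exactly when $\alpha\ne0$. Therefore $\cJ=\mathcal I_\Gamma\cL$ in a neighborhood of $\Gamma$, and $\cL|_\Gamma$ is a direct summand of $\cL/\cJ$.

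On $\Gamma$ we have $u_i/u_j=y_i/y_j$, and hence $\theta_i=\theta_j$. So the $\theta_i$ glue to a nonzero section of $\cL|_\Gamma$. On the other hand $H^0(B,\omega_B)\subseteq\omega_A$, so $H^0(P,\cL)=0$ by (\ref{eqn: no sections}). It follows that $H^1(P,\cJ)\ne0$. This group is a graded piece of $H^1(B,\cJ(\fa\cO_B))=H^1(Y,\omega_Y(-D))$.
\end{proof}

\begin{proposition}\label{prop: toric F-rational}
The generic hypersurfaces of $\fa_+$ and of $\fa$ are F-rational, provided that the chosen generators include all monomials of degree $2n+3$ in $\fa_+$.
\end{proposition}

\begin{proof}
Let $R=A[w]/(G)$ be either ring, and let $N\subseteq\omega_R$ be a nonzero stable submodule. One of the generators is a power of $y_n$. So $R[y_n^{-1}]$ is a polynomial ring over $A[y_n^{-1}]$, and it is F-rational. By Theorem \ref{thm: Smith} there is $Q=p^a$ with $y_n^{Q-1}\omega_R\subseteq N$.

Put $W=w_1\cdots w_r$. The module $\omega_R$ is generated by the elements $\mu W$, where $\mu=u^\beta\Pi$ and $|\beta|=q-1$. Fix such a $\mu$. Put $\nu=y_{q+6}\cdots y_n$, which is divisible by $y_n$ because $q\ge5$. The monomial $\mu/\nu$ has degree $3q$ in the $u_i$ and degree $q+5$ in the $y_i$, so it is one of the generators, say $f_1$. The element
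$$\eta=(\nu\,w_2\cdots w_r)^{Q-1}\mu W$$
lies in $N$.

The exponent of $w_1$ in $\eta$ is $1$. So the only term of $G^{Q-1}\eta$ in which this exponent is divisible by $Q$ is $(w_1f_1)^{Q-1}\eta=(\mu W)^Q$. Hence $\mu W=\Phi_R^a(\eta)\in N$. Thus $N=\omega_R$, and $R$ is F-rational by Theorem \ref{thm: Smith}.
\end{proof}

\section{Constants of a nilpotent derivation}

In this section we construct the klt examples. We start from a graded ring whose lower local cohomology lives in a sparse finite set of degrees. A suitable Veronese subring avoids these degrees and is Cohen-Macaulay. The ideal $\fa_-$ then makes one of the avoided degrees appear on the resolution.

\subsection*{The ring of constants}
Let $n$ be a large integer, with $n\equiv3\pmod4$ if $p=2$. Let
$$S=k[x_{i,j}\mid1\le i\le n,\ 0\le j\le p-1],\qquad\deg x_{i,j}=j.$$
Let $\delta$ be the derivation with $\delta x_{i,j}=x_{i,j+1}$ for $j<p-1$ and $\delta x_{i,p-1}=0$. It has degree one and $\delta^p=0$. The ring $C=\ker\delta$ is a normal graded domain that contains $S^p$.

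If $p$ is odd, we put $T=C$. If $p=2$, then $C$ is also graded by the parity of the degree in the variables $x_{i,0}$, and we let $T$ be its even part. We set
$$T_0=k[x_{1,0}^p,\dots,x_{n,0}^p],\quad P=\Proj T,\quad N=n(p-1),\quad\iota=\frac{pN}2-p+1.$$
Thus $P$ is projective over $T_0$, with fibers of dimension $N-1$. Let $\Sigma$ be the set of integers $b$ with $0<b<\iota$ such that $b\equiv0,1\pmod p$ when $p$ is odd, and such that $b$ is even when $p=2$.

The methods in the next lemma are classical, see \cite{AF,AA,Sa}. Quotients by groups of order $p$ are also the source of the examples in \cite{Ya}.

\begin{lemma}\label{lem: constants}
With the notation above, the following hold.
\begin{enumerate}[(1)]
\item $\delta^{p-1}(S)=C_+$, the ideal of elements of positive degree.
\item If $0<i<N-1$ and $b\notin\Sigma$, then $H^i(P,\cO_P(-b))=0$. If $b\in\Sigma$ is divisible by $p$, then $H^{2b/p}(P,\cO_P(-b))\cong T_0$.
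\item $\Hom_C(S,C)=S\cdot\delta^{p-1}$, and $\omega_T\cong T(-\iota)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We work with modules over the Hopf algebra $k[\delta]/(\delta^p)$. The tensor product of a free module with any module is free. The span $E$ of $x_{i,0},\dots,x_{i,p-1}$ is free. For $0<j<p$ the module $\wedge^jE$ is a summand of $E^{\otimes j}$, so it is free as well, while $\wedge^pE=k$. For $m>0$ consider the exact Koszul complex
$$0\to\Sym^{m-p}E\to\wedge^{p-1}E\otimes\Sym^{m-p+1}E\to\dots\to E\otimes\Sym^{m-1}E\to\Sym^mE\to0.$$
Its inner terms are free, so $\Sym^mE$ and $\Sym^{m-p}E$ have the same number of non-free Jordan blocks. This number is $1$ if $p\mid m$ and $0$ otherwise. When $p\mid m$, the line spanned by $x_{i,0}^m$ is a direct summand, with the part of positive degree as a complement. Hence $\Sym E$ is the sum of $k[x_{i,0}^p]$ and a free module. Tensoring over $i$, we find that $S$ is the sum of $T_0$ and a free module. So $C=T_0\oplus\delta^{p-1}(S)$, which proves (1).

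(2) Let $U=\Spec C\setminus V(C_+)$. The vector field $\delta$ has no zeros over $U$, so $\Spec S\to\Spec C$ is an $\alpha_p$-torsor over $U$. Locally on $U$ we have $S=C[h]/(h^p-c)$ with $\delta=d/dh$. In particular $U$ is smooth, and the complex
$$S\xrightarrow{\delta}S(1)\xrightarrow{\delta^{p-1}}S(p)\xrightarrow{\delta}S(p+1)\xrightarrow{\delta^{p-1}}S(2p)\to\cdots$$
gives a resolution of $\cO_U$.

The ideal $S_+$ is generated by $N$ variables. So on $U$ the sheaf associated to $S$ has global sections $S$ and no cohomology in degrees $0<i<N-1$. The complex therefore computes $H^i(U,\cO_U)$ for $i<N-1$. By the proof of (1), for $0<i<N-1$ this group is a copy of $T_0$. It sits in degree $-pa$ if $i=2a$, and in degree $-pa-1$ if $i=2a+1$. The range $0<i<N-1$ corresponds to the degrees $-b$ with $0<b<\iota$. When $p=2$, the map $\delta$ changes parity, so the $i$-th group has parity $i$. This proves (2).

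(3) The local description shows that $\delta^{p-1}$ generates $\Hom_C(S,C)$ over $U$, and hence everywhere by reflexivity.

We claim that $C$ is factorial. Every height one prime of $C$ has the form $fS\cap C$ with $f\in S$ irreducible. If $\delta f=0$, this prime is $fC$. Otherwise $f\nmid\delta f$, because $\delta$ is nilpotent and preserves the ordinary degree of polynomials. Then the exponent of $f$ in any element of $C$ is divisible by $p$, and the prime is $f^pC$. This proves the claim.

It follows that $\omega_C$ is free. Now $S(-pN/2)=\omega_S=\Hom_C(S,\omega_C)$ shows that its generator has degree $\iota$. When $p=2$, the generator of $\omega_S$ has parity $n$, so that of $\omega_C$ has parity $n-1$, which is even. Since $\omega_T$ is the even part of $\omega_C$, we get $\omega_T\cong T(-\iota)$ in all cases.
\end{proof}

\begin{lemma}\label{lem: local structure}
Let $b$ be a multiple of $(p-1)!$. Then $\cO_P(b)$ is locally generated by a unit of degree $b$, and $T_b$ has no base points if $b\ge p^3$. Moreover, $P$ is \'etale locally toric in such a way that the divisors $\{x_{i,p-1}=0\}$ are torus invariant.
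\end{lemma}

\begin{proof}
Let $p=2$. The elements $x_{i,1}\in T_1$ have no common zero on $P$, which gives the first assertion. Fix $a$ and put $x_i'=x_{i,0}+x_{a,0}x_{i,1}/x_{a,1}$ for $i\ne a$. The chart $\{x_{a,1}\ne0\}$ of $P$ is the spectrum of the toric ring generated by $x_{a,0}^2$, the ratios $x_{i,1}/x_{a,1}$, and the products $x_i'x_j'$.

Let $p$ be odd, and take a closed point of $U$. Choose $i$ and the smallest $j\ge1$ such that $x_{i,j}\neq0$ at this point. Let $h=x_{i,j-1}-c$, where $c$ is the value of $x_{i,j-1}$ there. It is homogeneous, because $c=0$ when $j\ge2$. The element $\phi=\delta^{p-1}(h^{p-1})\in T$ has degree $j(p-1)$, and its value at the point is that of $(p-1)!\,x_{i,j}^{p-1}$, which is nonzero. The element $x_{i,j}^p\in T$ has degree $jp$. So $\psi=x_{i,j}^p/\phi$ is a local unit of degree $j$. Moreover, every multiple of $j$ that is at least $p^3$ is the degree of a monomial in $\phi$ and $x_{i,j}^p$. This proves the first assertion.

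Since $p\nmid j$, the map $\mathbb G_m\times\{\psi=1\}\to U$ is \'etale, and $P$ is locally the quotient of the smooth scheme $\{\psi=1\}$ by $\mu_j$. The homogeneous functions $x_{1,p-1},\dots,x_{n,p-1}$ have independent differentials on $U$, because they do on $\Spec S$. Those that vanish at a given point of $\{\psi=1\}$ are therefore part of a system of local coordinates on which the stabilizer acts diagonally. These coordinates give the toric chart.
\end{proof}

\subsection*{The Veronese subring and its ideals}
We now choose an integer $e$ in one of two ways.
\begin{itemize}
\item[(G)] Let $e=\iota/2$. If $p$ is odd, take $n=2n'$ with $n'p\equiv1\pmod{2(p-1)!}$.
\item[(F)] Let $p$ be odd. Let $e$ be the least multiple of $(p-1)!$ with $e>\iota/2$ and $e\equiv2\pmod p$.
\end{itemize}
In both cases $(p-1)!$ divides $e$, and no multiple of $e$ lies in $\Sigma$. Indeed $2e\ge\iota$, and in case (G) we have $2e\equiv1\pmod p$ if $p$ is odd, while $e$ is odd if $p=2$.

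Choose a multiple $s$ of $(p-1)!$ with $1\le s\le p!$ such that $d:=s(p-1)$ satisfies $p\mid\iota-e+d$. Since $e\le\iota/2+p!$, for large $n$ we have
\begin{equation}\label{eqn: numerics}
n\ge s,\qquad e-4d\ge p^3,\qquad3e\le(n-2)p(p-1)<2\iota.
\end{equation}
Let $g=x_{1,p-1}\cdots x_{s,p-1}\in T_d$, and let $Z\subseteq P$ be the Cartier divisor that it defines.

Put $L=\cO_P(e)$ and $T^{(e)}=\bigoplus_jT_{je}$. The canonical module of $T^{(e)}$ is $\bigoplus_jT_{je-\iota}$, and $\omega_P=\cO_P(-\iota)$. By Lemma \ref{lem: constants}(2), $T^{(e)}$ is Cohen-Macaulay over the generic point of $\Spec T_0$. By duality, over that point we have
\begin{equation}\label{eqn: Kodaira}
H^i(P,\omega_P\otimes L^j)=0\quad\text{for all }i,j>0.
\end{equation}
The non-Cohen-Macaulay locus is closed and homogeneous, and (\ref{eqn: Kodaira}) is automatic for $j\gg0$. So both properties hold over a dense open subset of $\Spec T_0$. If $p$ is odd they hold everywhere, because the translations $x_{i,0}\mapsto x_{i,0}+c_i$ act on $T$. If $p=2$, we invert a nonzero element of $T_0$ to make them hold, and keep the same notation.

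Let $A=T^{(e)}[z]$. This is a normal Cohen-Macaulay domain, and it is Gorenstein in case (G). We set
$$\fa_+=z^2A+T_{3e}A,\qquad\fa_-=g^4\,T_{e-4d}A,\qquad\fa=\fa_++\fa_-.$$
Both $\fa_+$ and $\fa$ have height $N+1$.

\begin{proposition}\label{prop: klt}
The pairs $(\Spec A,\fa_+)$ and $(\Spec A,\fa)$ are klt. Each of the two ideals becomes an invertible sheaf $\cO_Y(-D)$ on a resolution $Y\to\Spec A$ with $H^i(Y,\omega_Y)=0$ for $i>0$. The higher cohomology of $\omega_Y(-D)$ is zero for $\fa_+$ and nonzero for $\fa$.
\end{proposition}

\begin{proof}
Let $B=\big(\Spec_P\bigoplus_{j\ge0}L^j\big)\times\bA^1$, which is projective and birational over $\Spec A$. Let $t$ be a local generator of $L$, viewed as a function on $B$, and let $\gamma$ be a local equation of $Z$. By Lemma \ref{lem: local structure} and (\ref{eqn: numerics}),
$$\fa_+\cO_B=(z^2,t^3),\qquad\fa\cO_B=(z^2,t^3,t\gamma^4),$$
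and both ideals are locally toric. Let $Y\to B$ be given by Lemma \ref{lem: toric}. The pushforward of $\omega_B$ to $P$ is
\begin{equation}\label{eqn: pieces}
\bigoplus_{j,l\ge1}(\omega_P\otimes L^j)\,z^{l-1}dz.
\end{equation}
So $H^i(Y,\omega_Y)=0$ for $i>0$ by (\ref{eqn: Kodaira}).

The sheaf $\cO_P(1)$ is locally generated by a unit of degree one wherever some $x_{i,1}$ is nonzero, hence in codimension one. Thus $-K_P\sim_{\mathbb Q}(\iota/e)L$. It follows that the canonical divisor of $\Spec A$ is $\mathbb Q$-Cartier, with pullback $K_B+(1-\iota/e)\{t=0\}$. The variety $B$ is klt and the pair $(B,\{tz=0\})$ is log canonical, as both are locally toric. So every divisorial valuation $v$ over $\Spec A$ has positive log discrepancy $a(v)$, and
$$a(v)\ge v(z)+\frac\iota e\,v(t).$$
On the other hand, $v(\fa)\le v(\fa_+)\le v(z)+\frac32v(t)$. If $v(t)>0$, then $a(v)>v(\fa_+)$ because $\iota/e>3/2$. If $v(t)=0$, then $v(\fa_+)=0<a(v)$. Hence both pairs are klt.

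By Lemma \ref{lem: toric}, $\cJ(\fa_+\cO_B)$ is the sum of the terms of (\ref{eqn: pieces}) with $j/3+l/2>1$. It has no higher cohomology by (\ref{eqn: Kodaira}).

We next compute the part of $\cJ(\fa\cO_B)$ with $j=l=1$. Take a toric chart of $P$ with cone $\sigma$, on which $Z$ is defined by $\chi^c$. The form $\chi^mtz$ lies in $\cJ(\fa\cO_B)$ if and only if there are real numbers $\alpha_1,\alpha_2,\alpha_3\ge0$ with sum $1$ such that
$$2\alpha_1<1,\qquad3\alpha_2+\alpha_3<1,\qquad m-4\alpha_3c\in\operatorname{int}\sigma.$$
The first two inequalities force $\alpha_3>1/4$, and they allow $\alpha_3$ to be arbitrarily close to $1/4$. So the condition is that $m-c\in\operatorname{int}\sigma$. The part in question is therefore
$$\omega_P\otimes L\otimes\cO_P(-Z)=\cO_P(-b),\qquad b=\iota-e+d.$$
By our choices $p\mid b$ and $0<b<\iota$. Lemma \ref{lem: constants}(2) now gives $H^{2b/p}(Y,\omega_Y(-D))\ne0$.
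\end{proof}

\begin{proposition}\label{prop: klt F-rational}
In case (F), the generic hypersurfaces of $\fa_+$ and of $\fa$ are F-rational for suitable generators.
\end{proposition}

\begin{proof}
By (\ref{eqn: numerics}) there is a monomial $\mu$ of degree $3e-p+1$ in the variables $x_{i,j}$ with $1<i<n$ and $j\ge1$, all of whose exponents are at most $2$. Put
$$f_1=z^2,\qquad f_2=\delta^{p-1}(x_{1,0}\,\mu)\in T_{3e}.$$
The only term of $f_2$ that involves $x_{1,p-1}$ is $x_{1,p-1}\mu$. Extend $f_1,f_2$ to generators of $\fa_+$, and then of $\fa$, that are homogeneous for the ordinary degree of polynomials. Let $R=A[w]/(G)$ be either generic hypersurface, and let $R'=S[z,w]/(G)$. Then $R'$ is also a generic hypersurface, and $R\subseteq R'$ is a finite extension of domains.

We first show that $R'$ is F-rational. The ring $R'[x_{n,1}^{-1}]$ is regular, since $T_{3e}$ has no base points. The polynomial $x_{n,1}G^{p-1}$ contains the monomial
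$$x_{n,1}\,z^{p-1}\,(w_1w_2\,x_{1,p-1}\,\mu)^{(p-1)/2}$$
with coefficient $\binom{p-1}{(p-1)/2}\ne0$, and all exponents of this monomial are less than $p$. By Glassbrenner's criterion \cite{Gl}, these two facts imply that $R'$ is strongly F-regular at the origin. Since $G$ is homogeneous for a positive grading, $R'$ is strongly F-regular, and hence F-rational.

By Lemma \ref{lem: constants}(1) and (3), the trace $\omega_S\to\omega_T$ has image $T_+\omega_T$. This is the part of $\omega_T$ of degree greater than $\iota$. The trace $\omega_T\to\omega_{T^{(e)}}$ is the projection onto the degrees divisible by $e$, and $e\nmid\iota$ because $e<\iota<2e$. So the composite is surjective. Adjoining $z,w$ and reducing modulo $G$, we see that the trace $\omega_{R'}\to\omega_R$ is surjective.

This map commutes with the traces of Frobenius. The preimage of a nonzero stable submodule of $\omega_R$ is therefore nonzero and stable, so it is all of $\omega_{R'}$. By surjectivity the submodule is $\omega_R$, and $R$ is F-rational by Theorem \ref{thm: Smith}.
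\end{proof}

\section{The main result}

We can now put the pieces together.

\begin{theorem}\label{thm: main}
Let $k$ be an algebraically closed field of characteristic $p>0$. For each of the following conditions there is a normal Cohen-Macaulay affine variety $X$ over $k$, with a resolution $\pi\colon\tX\to X$, that satisfies the condition and does not have rational singularities.
\begin{enumerate}[(1)]
\item $X$ is F-rational and $R^1\pi_*\omega_{\tX}\ne0$.
\item $X$ is Gorenstein and canonical.
\item $X$ is F-rational and klt (here we assume $p>2$).
\end{enumerate}
In each case there is a flat family over $\bA^1$ whose fiber over $0$ has rational singularities and whose other closed fibers are isomorphic to $X$.
\end{theorem}

\begin{proof}
For (1), take $A$ and $\fa_\pm$ from Section 4. For (2) and (3), take them from Section 5, in case (G) and case (F) respectively. Choose generators $f_1,\dots,f_m$ of $\fa_+$ and $f_{m+1},\dots,f_r$ of $\fa_-$. In (1) and (3), choose them as in Propositions \ref{prop: toric F-rational} and \ref{prop: klt F-rational}. For $\lambda\in k$, let $X_\lambda\subseteq\Spec A[w]$ be defined by
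$$\sum_{j\le m}w_jf_j+\lambda\sum_{j>m}w_jf_j=0.$$
This equation is a nonzerodivisor for every $\lambda$, so the $X_\lambda$ form a flat family $\mathcal X\to\bA^1$. Let $X=X_1$, the generic hypersurface of $\fa$. Rescaling $w_{m+1},\dots,w_r$ shows that $X_\lambda\cong X$ for $\lambda\ne0$. The fiber $X_0$ is a generic hypersurface of $\fa_+$.

Proposition \ref{prop: generic} applies to $X$ and to $X_0$. In (1) this follows from Proposition \ref{prop: toric nonvanishing}, from Lemma \ref{lem: toric} for the monomial ideal $\fa_+$, and from the rationality of the toric ring $A$. In (2) and (3) it follows from Proposition \ref{prop: klt}. The same results show that the canonical sheaf of the resolution of $X$ has a nonzero higher direct image, which in (1) is the first one, and that the canonical sheaf of the resolution of $X_0$ has none. By (\ref{eqn: duality}) and Theorem \ref{thm: CR}, $X$ does not have rational singularities.

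In (1), both $X$ and $X_0$ are F-rational by Proposition \ref{prop: toric F-rational}. In (2) and (3), both are klt by Propositions \ref{prop: generic} and \ref{prop: klt}. In (2) they are Gorenstein, so their discrepancies are integers and they are canonical. In (3) they are F-rational by Proposition \ref{prop: klt F-rational}. In every case the first equality of (\ref{eqn: duality}) holds for $X_0$, so $X_0$ has rational singularities.
\end{proof}

\begin{remark}
The deformation statement in Theorem \ref{thm: classical} also fails in its local form. By Proposition \ref{prop: generic}, the non-rational locus of $X$ contains a closed point $x$ with $w=0$. The rescaling fixes $x$, so $\mathcal X$ is not rational along $\{x\}\times(\bA^1\setminus0)$. Thus no neighborhood of $(x,0)$ in $\mathcal X$ has rational singularities, although the Cartier divisor $X_0$ does.

The splitting criterion fails as well. For our examples the composite $\omega_X=\pi_*\omega_{\tX}\to\mathbf R\pi_*\omega_{\tX}\to\omega_X$ is the identity. By duality $\cO_X\to\mathbf R\pi_*\cO_{\tX}$ splits, but it is not an isomorphism.
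\end{remark}

\begin{remark}
Localizing the example in (1) at the generic point of $\{0\}\times\bA^r$ gives an F-rational local ring of dimension $4q+1$ that is not rational. For $p\ge5$ we may take $q=p$. This example also shows that the klt hypothesis in the vanishing theorem of \cite{BKR} cannot be replaced by F-rationality.
\end{remark}

Finally, we point out two questions that our constructions leave open. First, the dimensions of the examples grow with $p$, and we do not know whether every F-rational threefold has rational singularities. Second, we do not know whether a strongly F-regular variety, or even a Gorenstein F-rational one, can fail to be rational. In Section 5 the Gorenstein property comes from $e\mid\iota$, whereas the proof of F-rationality needs $e\nmid\iota$.

\end{document}
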